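\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\cZ}{\mathcal Z}
\newcommand{\D}{\mathscr D}\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\pr}{pr}
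\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\RE}{Re}

\begin{document}
\title[A Borel--Weil theorem for homogeneous spaces]{A Borel--Weil theorem for the discrete spectrum of reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E46, 43A85, 32C38}
\keywords{Plancherel measure, homogeneous space, discrete series, $\mathscr D$-module, nearby cycles}

\begin{abstract}
Let $G_\R$ be a real linear reductive group and let $H_0$ be a reductive subgroup, not necessarily symmetric or spherical. We describe the discrete part of $L^2(H_0\backslash G_\R)$ algebraically, with exact multiplicities and at all infinitesimal characters. It consists of the invariant sections of finitely many families of $\D$-modules on a product of two flag varieties. These are the nearby cycles at infinity of the complex double coset $HK$. Discrete series with singular infinitesimal character correspond to Jordan blocks of the monodromy.

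We deduce that the discrete spectrum is a finite sum of cones of Zuckerman translates, and that Frobenius reciprocity holds in $L^2$ for all Harish-Chandra discrete series. The proofs rest on an integral formula for the whole Plancherel measure.
\end{abstract}
\maketitle

\section{Introduction}

Fix a connected complex reductive group $G$, an antiholomorphic involution $\sigma$, and an open subgroup $G_\R$ of $G^\sigma$. Let $\theta$ be a holomorphic involution commuting with $\sigma$ such that $U=G^{\sigma\theta}$ is compact. Put $K_\R=G_\R\cap U$ and let $K$ be its complexification. Let $H_0\subset G_\R$ be a closed $\theta$-stable subgroup with finitely many components. We assume that $\fh_0$ is a real form of the Lie algebra of its Zariski closure $H$. Every reductive algebraic subgroup is conjugate to such an $H_0$. Write $K_H$ for the complexification of $H_0\cap K_\R$.

We study the regular representation $\Pi$ of $G_\R$ on $L^2(X_0)$, where $X_0=H_0\backslash G_\R$. Its irreducible subrepresentations are the \emph{discrete series} of $X_0$. Finding all of them is Problem 3.1 in Kobayashi's list \cite{Ko22}. The following cases have been studied.
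\begin{itemize}
\item For group manifolds the answer is due to Harish-Chandra, and for symmetric spaces to Flensted-Jensen \cite{FJ80} and Oshima--Matsuki \cite{OM}; see \cite{Bi} for a treatment by $\D$-modules. The Plancherel formula for symmetric spaces is proved in \cite{De98,BS}.
\item For real spherical spaces, $L^2(X_0)$ is built from twisted discrete series of boundary degenerations \cite{DKKS}, and the infinitesimal characters of discrete series lie in a lattice \cite{KKOS}.
\item Beyond spherical spaces, there are constructions for special families \cite{Ko92,Ko98} and criteria for $\Pi$ to be tempered \cite{BK} or square integrable \cite{MO}.
\end{itemize}
For general $X_0$, Harris and Oshima \cite{HO}, extending \cite{HW}, identified the asymptotic cone of the Plancherel support with the image of the moment map, away from a singular set. They deduced a sufficient condition for discrete series to exist. An asymptotic cone does not tell whether a given representation occurs, or how often. Our aim is an exact result.

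We need some notation. Let $T\subset G$ be a maximal torus stable under $\sigma$ and $\theta$, with character lattice $\Lambda$ and Weyl group $W$. Let $\fa\subset\ft$ be the real span of the cocharacters. We identify $\fa$ with $\fa^*$ by a rational inner product invariant under $W$ and $\theta$. Real parts in $\ft^*$ are taken with respect to $\fa^*$. Fix opposite Borel subgroups $B^\pm=TN^\pm$, let $\rho$ be the half sum of the positive roots, and put
\[
\varpi(\lambda)=\prod_{\alpha>0}\langle\lambda,\alpha^\vee\rangle,\qquad
\mathbb B=G/B^+\times B^-\backslash G,\qquad G_\infty=(G/N^+\times N^-\backslash G)/T .
\]
Then $G_\infty\to\mathbb B$ is a $T$-torsor. A polynomial $q$ on $\ft^*$ defines an invariant operator $q(\bl)$ along the fibers, which acts by $q(\chi)$ on functions homogeneous of degree $\chi-\rho$.

Let $Z=H\times_{K_H}K$. Multiplication $i\colon Z\to G$ is a finite covering of the closed double coset $HK$. The invariant volume form of $Z$, defined up to sign, makes $\cO_Z$ a right $\D$-module. Let $\cM$ be its direct image, viewed as a left $\D_G$-module by means of an invariant volume form on $G$. Thus $\cM$ is a module of delta functions along $HK$.

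A primitive, strictly dominant cocharacter $Y$ defines a divisor at infinity of $G$ whose punctured normal bundle is $G_\infty$. Let $\cE^Y$ be the Kashiwara--Malgrange specialization of $\cM$ along this divisor. It is an $H\times K$-equivariant holonomic $\D$-module on $G_\infty$. In Lemma~\ref{lem:generic} we cut the dominant cone by finitely many rational hyperplanes into open \emph{chambers}. For $Y$ in a chamber, $\cE^Y$ is the sum of its generalized eigensheaves $\cE^Y_\chi$ for $\bl$. These are twisted $\D$-modules of finite length on $\mathbb B$.

\begin{theorem}\label{thm:main}
Every discrete series of $X_0$ has infinitesimal character in $\fa^*$. Let $C$ be a chamber, let $Y\in C$, and let $\chi\in\overline C$. Then the $(\g,K)$-module
\[
\Gamma\bigl(\mathbb B,\ \varpi(\bl)\,\cE^Y_\chi\bigr)^H
\]
embeds, with dense image, into the subspace of $L^2(X_0)$ with infinitesimal character $\chi$. In particular it is semisimple and unitarizable. Every irreducible representation with infinitesimal character $\chi$ has the same multiplicity, finite or infinite, in this module and in $L^2(X_0)$.
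\end{theorem}

\begin{remark}
For compact $G_\R$ we have $\cM=\cO_G$, and Theorem~\ref{thm:main} combines the Peter--Weyl and Borel--Weil theorems. If $\chi$ is regular, then $\varpi(\bl)$ is invertible on $\cE^Y_\chi$ and may be omitted. If $\chi$ is singular, it is nilpotent: up to a unit it is a product of logarithms of unipotent monodromies.
\end{remark}

Only one $Y$ is needed for each chamber. This gives a finite description of the whole discrete spectrum. Let $F_\nu$ be the irreducible $G$-module with highest weight $\nu$. If $\pi$ has dominant infinitesimal character $\chi$, write $\pi[\nu]$ for the component of $\pi_K\otimes F_\nu$ with infinitesimal character $\chi+\nu$.

\begin{theorem}\label{thm:cones}
There are finitely many irreducible representations $\pi_1,\dots,\pi_n$ and dominant weights $\nu_{j1},\dots,\nu_{jd_j}\in\Lambda$, possibly zero, such that
\[
L^2(X_0)_{\rm disc}\simeq\bigoplus_{j=1}^n\ \widehat{\bigoplus_{k\in\N^{d_j}}}\ \pi_j[k_1\nu_{j1}+\dots+k_{d_j}\nu_{jd_j}].
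\]
Each $\nu_{jl}$ is orthogonal to the roots for which the infinitesimal character of $\pi_j$ is singular, and all summands are irreducible.
\end{theorem}

So the discrete multiplicities are exact counts of lattice points. For Harish-Chandra's discrete series the sheaves can be eliminated from the answer.

\begin{theorem}\label{thm:frob}
If $\pi$ is a discrete series of the group $G_\R$, then
\[
\dim\Hom_{G_\R}(\pi,L^2(X_0))=\dim\Hom_{\fh,K_H}(\pi_K,\C)\qquad\text{in }\N\cup\{\infty\}.
\]
\end{theorem}

No continuity or growth condition is imposed on the right, and $\Pi$ need not be tempered.

These theorems rest on a formula which also covers the continuous spectrum. Let $R$ denote the right regular action. The space $M=\Gamma(G,\cM)$ is spanned by the elements $R(\xi)\phi$ with $\xi\in\cU(\g)$ and $\phi\in\C[Z]$. It has a sesquilinear pairing with values in distributions on the complex group:
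\[
S\bigl(R(\xi)\phi,R(\xi')\phi'\bigr)=R(\xi)\overline{R(\xi')}\;i_*(\phi\overline{\phi'}\,dz).
\]
Restricting $\phi$ to the real form $H_0K_\R$ of $Z$ identifies $M^H$ with the $K_\R$-finite distributions on $X_0$ supported on the $K_\R$-orbit of the base point. For $u,v\in M^H$, let $m_{u,v}$ be the $W$-invariant measure on $\ft^*$ such that
\[
\int f\,dm_{u,v}=(f(\Pi)u,\theta v)
\]
for bounded, compactly supported, $W$-invariant $f$. Here $f(\Pi)$ acts on each constituent of $\Pi$ by the value of $f$ at its infinitesimal character. The space $M^H$ is cyclic, so these measures determine $\Pi$.

Put $g^*=\sigma\theta(g)^{-1}$. Let $\kappa(g)\in\fa$ be the dominant element such that $g^*g$ is conjugate to $e^{\kappa(g)}$. Let $\Delta=\sum_w\operatorname{sgn}(w)e^{w\rho}$. For $\varphi\in C_c^\infty(\fa)$ put
\[
\hat\varphi(\lambda)=\int_\fa\varphi(y)e^{\lambda(y)}dy,\qquad
F_\varphi=\Bigl(\Delta^{-1}\varpi(-\partial)\sum_{w\in W}w\varphi\Bigr)\circ\kappa\ \in C_c^\infty(G).
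\]
The sign $\doteq$ means equality up to a nonzero normalizing constant.

\begin{theorem}\label{thm:formula}
Let $u,v\in M^H$.
\begin{enumerate}[{\rm (i)}]
\item We have $\int\hat\varphi\,dm_{u,v}\doteq\langle S(u,v),F_\varphi\rangle$ for all $\varphi\in C^\infty_c(\fa)$.
\item The measure $m_{u,v}$ is a finite sum of analytic densities on affine spaces $c+\sqrt{-1}V$, where $V\subset\fa^*$ is a rational subspace and $c\in\fa^*$ is orthogonal to $V$.
\end{enumerate}
\end{theorem}

The densities in (ii) are iterated residues of the integrals \eqref{eq:igusa}.

The proof has an analytic part (\S\S\ref{sec:complex}--\ref{sec:residue}) and an algebraic part (\S\ref{sec:special}), which are compared in \S\ref{sec:form}. By Theorem~\ref{thm:formula}, a discrete series with infinitesimal character $\chi$ appears as a term of $S(u,v)$ growing like $e^{\chi-\rho}$ in the direction $\chi$. On a complex manifold, such terms are governed exactly by nearby cycles, thanks to the Hermitian duality of Kashiwara \cite{Ka87} and Sabbah \cite{Sa}. This is why we get existence of discrete series as well as upper bounds.

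Several other ideas are borrowed. The passage to the complex group is Flensted-Jensen's \cite{FJ78}, who obtained the spherical case of Theorem~\ref{thm:formula}(i) for $H_0=K_\R$. We use it as Delorme did for Arthur's multipliers \cite{De84}. The use of residues together with positivity follows Langlands and Heckman--Opdam \cite{HOp}. Specialization at infinity of $G$ was related to localization by Bezrukavnikov--Finkelberg--Ostrik \cite{BFO} and Ben-Zvi--Ganev \cite{BG}; Proposition~\ref{prop:onto} has a precursor for character sheaves in \cite[\S6]{BFO}. Averaging a distribution-valued pairing over the compact form is due to Schmid--Vilonen \cite{SV}.

We give no closed formula for the composition factors of $\cE^Y$. We also leave the following question open.

\begin{question}
Can the multiplicities in the continuous spectrum be read off from $\cE^Y$ for $Y$ on the walls of the chambers?
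\end{question}

\section{Reduction to the complex group}\label{sec:complex}

In this section we prove Theorem~\ref{thm:formula}(i). Let $\cZ$ be the center of $\cU(\g)$, acting through $R$, and let $\gamma\colon\cZ\to\C[\ft^*]^W$ be the Harish-Chandra isomorphism.

We first note two properties of $m_{u,v}$. The irreducible unitary representations containing a given $K_\R$-type have infinitesimal characters with bounded real part. By elliptic regularity, a $K_\R$-isotypic $u\in M^H$ is obtained by applying a polynomial in the Casimir operator to an $L^2$-function. Hence $m_{u,v}$ has polynomial growth and is supported in a strip $|\RE\lambda|\le A$.

Next, a $K_\R$-finite $L^2$-function with compact spectrum is real analytic. If it is orthogonal to $M^H$, it vanishes to infinite order on an orbit meeting every component of $X_0$, so it is zero. This is the cyclicity of $M^H$. In particular, if $P_\chi$ denotes the projection onto the subspace of $L^2(X_0)$ with infinitesimal character $\chi$, then
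\begin{equation}\label{eq:dense}
P_\chi M^H\text{ is dense in }P_\chi L^2(X_0).
\end{equation}

Write $\g_\R=\mathfrak k_\R+\mathfrak p_\R$.

\begin{fact}[Mostow; Flensted-Jensen \cite{FJ78}]\label{fact:FJ}
The map $(X,k)\mapsto Ue^Xk$ is a diffeomorphism $\mathfrak p_\R\times_{K_\R}K\to U\backslash G$. There is one function $j$ on $\mathfrak p_\R$ such that Haar measure is $j(X)\,du\,dX\,dk$ on $G$ in the coordinates $ue^Xk$, and is $j(X)\,dk_1\,dX\,dk_2$ on $G_\R$ in the coordinates $k_2e^{2X}k_1$. The same holds for $(H,K_H,H_0)$.
\end{fact}

The equality of the Jacobians comes from $\sinh2x=2\sinh x\cosh x$. The spherical functions of $G$ are \cite[Ch.~IV]{He}
\[
\Phi_\chi=\frac{\varpi(\rho)}{\varpi(\chi)}\,\frac{\sum_w\operatorname{sgn}(w)e^{w\chi}}{\Delta}\circ\kappa .
\]
They satisfy $R(z)\Phi_\chi=\gamma(z)(\chi)\Phi_\chi$. For $F\in C_c^\infty(U\backslash G/U)$ put $\tilde F(\chi)=\int_GF\Phi_\chi$. Since $\kappa_*dg\doteq\Delta^2dy$, we have $\tilde F_\varphi(\chi)\doteq\sum_w\hat\varphi(w\chi)$. So Theorem~\ref{thm:formula}(i) follows from the next proposition.

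\begin{proposition}\label{prop:bridge}
We have $\langle S(u,v),F\rangle\doteq\int\tilde F\,dm_{u,v}$.
\end{proposition}

\begin{proof}
We may take $u=R(\xi)\phi$ and $v=R(\xi')\phi'$ with $\phi,\phi'\in\C[K_H\backslash K]$. Let $F'\in C_c^\infty(U\backslash G)$ be obtained from $F$ by the transpose of $R(\xi)\overline{R(\xi')}$. Define $\psi\in C_c^\infty(G_\R)$ by
\[
\psi(k_2^{-1}e^{2X}k_1)=\int_KF'(e^Xk)\,\phi(k_1^{-1}k)\,\overline{\phi'(k_2^{-1}k)}\,dk
\qquad(k_1,k_2\in K_\R,\ X\in\mathfrak p_\R).
\]
This is well defined because $F'$ is left $U$-invariant. Fact~\ref{fact:FJ} for $H$ gives
\begin{equation}\label{eq:period}
\langle S(u,v),F\rangle=\int_ZF'\phi\overline{\phi'}\,dz\doteq\int_{H_0}\psi=(\Pi(\psi)\delta,\delta),
\end{equation}
where $\delta$ is the delta function at the base point of $X_0$.

Let $\pi$ be irreducible and unitary with infinitesimal character $\chi$. For $a,b\in\pi_K$ put $f_{a,b}(Ue^Xk)=(\pi(e^{2X})\pi(k)a,\pi(k)b)$. Locally, $f_{a,b}(g)$ is the holomorphic extension of $(\pi(\cdot)a,b)$ evaluated at $g^*g$. Hence
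\[
R(\xi)\overline{R(\xi')}f_{a,b}=f_{\pi(\xi)a,\,\pi(\theta\xi')b}.
\]
In particular $f_{a,b}$ is an eigenfunction of $\cZ$, so its right $U$-average is $(a,b)\Phi_\chi$.

Put $\pi[\phi]=\int_{K_\R}\phi(k)\pi(k^{-1})dk$. Then $\int_{K_\R}\phi(k_1^{-1}k)\pi(k_1)a\,dk_1=\pi(k)\pi[\phi]a$ for all $k\in K$. Fact~\ref{fact:FJ} for $G$ now gives
\[
(\pi(\psi)a,b)\doteq\int_GF'f_{\pi[\phi]a,\,\pi[\phi']b}
=\tilde F(\chi)\,\bigl(\pi(\xi)\pi[\phi]a,\ \pi(\theta\xi')\pi[\phi']b\bigr).
\]
By direct integration the same identity holds for $\Pi$. It extends to distribution vectors, since $\tilde F$ decays rapidly on strips. Take $a=b=\delta$ and use \eqref{eq:period}.
\end{proof}

\section{Residues and the support of spectral measures}\label{sec:residue}

In this section we prove Theorem~\ref{thm:formula}(ii). Let $PW=\{\hat\varphi:\varphi\in C_c^\infty(\fa)\}$ and $r=\dim\fa$. A \emph{flat} is a rational affine subspace $L\subset\ft^*$. Write $L=c_L+V_L\otimes\C$ with $V_L\subset\fa^*$ and $c_L\in V_L^\perp$, and put $L^t=c_L+\sqrt{-1}V_L$.

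Call a meromorphic function on $L$ \emph{tame} if, on each strip $|\RE\lambda|<A$, it becomes holomorphic of polynomial growth after multiplication by finitely many nonzero rational affine forms. Let $\mathscr R_d$ be the span of the functionals
\begin{equation}\label{eq:contour}
PW\ni f\mapsto\int_{p+\sqrt{-1}V_L}J\,\partial^\beta f .
\end{equation}
Here $\dim L\le d$, the function $J$ is tame on $L$, and $p\in L\cap\fa^*$ is not on a pole. By the residue theorem, moving $p$ changes \eqref{eq:contour} by an element of $\mathscr R_{d-1}$.

\begin{lemma}\label{lem:contour}
The functional $f\mapsto\int f\,dm_{u,v}$ lies in $\mathscr R_r$.
\end{lemma}

\begin{proof}
It suffices to treat $W$-invariant $f$, so let $f=\tilde F$. Choose dominant weights $\nu_1,\dots,\nu_r$ forming a basis of $\fa^*$, and write $\lambda=\sum\lambda_l\nu_l$. Let $v_l\in F_{\nu_l}$ be a unit highest weight vector and put $h_l(g)=\|gv_l\|^2$. The inversion formula and Harish-Chandra's integral for $\Phi_{-\lambda}$ give
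\[
F(g)\doteq\int_{\sqrt{-1}\fa^*}f(\lambda)\varpi(\lambda)^2\int_U\prod_lh_l(gk)^{-\lambda_l-\rho_l}\,dk\,d\lambda .
\]
Write $1=\psi_++\psi_-$ on $[0,\infty]$, with smooth $\psi_+$ vanishing near $0$ and $\psi_-$ vanishing near $\infty$. For $\epsilon\in\{\pm1\}^r$, let $\Phi^\epsilon_\lambda(g)$ be the inner integral with the extra factor $\prod_l\psi_{\epsilon_l}(h_l(gk))$. In the corresponding term we may shift the contour to $\RE\lambda=A\epsilon$, with $A$ large. Let $h_0\ge1$ be a proper real polynomial on $G$ and put
\begin{equation}\label{eq:igusa}
I_\epsilon(s,\lambda)=\langle S(u,v),\,h_0^{-s}\Phi_\lambda^\epsilon\rangle .
\end{equation}
For $\RE s\gg0$ we obtain
\begin{equation}\label{eq:shift}
\langle S(u,v),h_0^{-s}F\rangle\doteq\sum_\epsilon\int_{\RE\lambda=A\epsilon}f\,\varpi^2\,I_\epsilon(s,\cdot).
\end{equation}

As in \cite{At}, compactify the real variety $Z\times U$ and resolve singularities, so that $h_0,\dots,h_r$ extend to maps to $\mathbb P^1(\R)$ and are locally monomials times units. Then $I_\epsilon$ is a finite sum of integrals
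\[
\int\prod_j|x_j|^{n_j+n_j's+\lambda(Y_j)}\,\eta(x,s,\lambda)\,dx
\]
with rational $n_j,n_j',Y_j$ and $n_j'\ge0$. The function $\eta$ is smooth and compactly supported in $x$. Its derivatives are entire in $(s,\lambda)$, with polynomial growth on strips. The cutoffs force $\epsilon_l\nu_l(Y_j)\ge0$ for all $l$.

For large $A$, the exponents with $Y_j\ne0$ therefore have positive real part when $\RE\lambda=A\epsilon$ and $\RE s>-1$. In that region the poles depend on $s$ alone. Integration by parts continues \eqref{eq:shift} to $\RE s>-1$. It also shows that the constant Laurent coefficient of $I_\epsilon$ at $s=0$ is tame. Take this coefficient in \eqref{eq:shift} and apply Proposition~\ref{prop:bridge}.
\end{proof}

Put $f^*(\lambda)=\overline{f(\theta\bar\lambda)}$. If $f$ is $W$-invariant, then $f^*=\bar f$ at the infinitesimal characters of unitary representations. Since $m_{u,\theta u}\ge0$, Theorem~\ref{thm:formula}(ii) follows from the next lemma by polarization.

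\begin{lemma}\label{lem:positive}
Let $m\ge0$ be a $W$-invariant measure of polynomial growth, supported in a strip. Suppose that $f^*=\bar f$ on its support for all invariant polynomials and all $f\in PW^W$, and that $m\in\mathscr R_d$. Then $m$ is a finite sum of analytic densities on spaces $L^t$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=-1$ we have $\int|f|^2dm=0$ for all $f\in PW^W$, so $m=0$.

Write $m$ as a sum of terms \eqref{eq:contour} over a finite $W$-stable set of flats. After moving contours and integrating by parts, a flat $L$ of dimension $d$ contributes $\sum_\beta\int J_\beta\,\partial^\beta f$, with a single contour and only normal derivatives. Fix such an $L$. Choose a $W$-invariant product $q$ of rational affine forms with $q|_L\neq0$. We require it to vanish to high order on the flats outside $WL$, and on the poles, within a large strip, of the terms belonging to $WL$. Then $qm$ is given by integrals over the spaces $wL^t$.

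For $f\in PW^W$, apply this to $q^*(ff^*)^n$. For some $k$ and all large $n$,
\[
\int|q|^2|f|^{2n}dm\le C_f\,n^k\sup_{|\RE\lambda|\le|c_L|}|f(\lambda)|^{2n},
\]
and the integral is zero if $f|_{WL}=0$. So every $\chi$ in the support of $|q|^2m$ lies in $WL$ and satisfies $|f(\chi)|\le\sup_{|\RE\lambda|\le|c_L|}|f|$.

Choose $g\in PW$ equal to $1$ at $\chi$ and to $0$ at its other conjugates. Let $f$ be the sum of the $W$-translates of $e^{s\langle\cdot,\RE\chi\rangle}g$, and let $s\to\infty$. This gives $|\RE\chi|\le|c_L|$. Since $\chi\in WL$, it follows that $\chi\in WL^t$.

Multiply $q$ by affine forms, nonzero on $L$, which vanish to high order on the other conjugates of $L$. Call the result $q_1$. Then
\[
\int_{L^t}q_1f\,dm=\sum_\beta\int J_\beta\,\partial^\beta(q_1f)\qquad(f\in PW).
\]
The left side depends only on $f|_L$. By descending induction, $J_\beta=0$ for $\beta\ne0$. By Fourier inversion, $m$ has density $J_0$ on $L^t\cap\{q_1\ne0\}$. A polar hyperplane meeting $L^t$ would meet it in real codimension one, which contradicts local integrability. So $J_0$ is analytic on $L^t$.

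Subtract these densities from $m$, for all $L$ of dimension $d$. The remainder is positive and $W$-invariant, and it lies in $\mathscr R_{d-1}$.
\end{proof}

\section{Specialization at infinity}\label{sec:special}

In this section we define the sheaves $\cE^Y_\chi$ and show that their sections come from $M$.

Let $\Omega=N^-TN^+$ and $M_\Omega=\Gamma(\Omega,\cM)$. The ring of differential operators on $\Omega$ is graded:
\[
\cA=\bigoplus_{\nu\in\Lambda}\cA_0t^\nu,\qquad \cA_0=\D(N^-\times N^+)\otimes\C[\bl],\qquad t^{-\nu}q(\bl)=q(\bl+\nu)t^{-\nu}.
\]
A primitive, strictly dominant $Y$ defines a smooth toroidal embedding $G_Y=G\sqcup\Sigma_Y$; see \cite[Ch.~6]{BKu}. It is covered by the $G\times G$-translates of
\[
\Omega_Y=N^-\times\operatorname{Spec}\C[t^\nu:\nu(Y)\le0]\times N^+ .
\]
Fix finitely many translates, called \emph{charts}, whose cells $N^-\times N^+$ cover $\mathbb B$. Over such a cell, $G_\infty$ is again $N^-\times T\times N^+$. An element $\xi\in\cU(\g\times\g)$ acts on $\Omega$ as $\xi_\infty$ plus terms whose degrees are nonzero sums of negative roots. Here $\xi_\infty\in\cA_0$ is its action on $G_\infty$. For $z\in\cZ$ we have $z_\infty=\gamma(z)(\bl)$.

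The module $\cM$ is regular holonomic with quasi-unipotent monodromy. Its direct image on $G_Y$ has an increasing Kashiwara--Malgrange filtration $V^a$, discretely indexed by $\mathbb Q$ \cite{Ka83}. We normalize it so that $t^\nu V^a=V^{a+\nu(Y)}$ and $\bl(Y)-a$ is nilpotent on $\gr^a$. Each $V^a$ is finitely generated on a chart over $\bigoplus_{\nu(Y)\le0}\cA_0t^\nu$. By definition $\cE^Y=\bigoplus_a\gr^a$.

Suppose that $\C[\bl]$ acts locally finitely on every $M_\Omega/V^k$. Then $\cE^Y=\bigoplus_\chi\cE_\chi^Y$ with $\cE^Y_\chi\subset\gr^{\chi(Y)}$. The sheaf $\cE^Y_{\chi+\nu}$ is the twist of $\cE^Y_\chi$ by the line bundle attached to $\nu\in\Lambda$. By holonomicity, each $\cE^Y_\chi$ has finite length and only finitely many cosets $\chi+\Lambda$ occur. Projecting $M_\Omega/V^k$, for $k\ll0$, onto a generalized eigenspace gives $\cA_0$-linear surjections
\[
\pr_\chi\colon M_\Omega\to\Gamma(N^-\times N^+,\cE_\chi^Y),\qquad \pr_{\chi+\nu}(t^\nu n)=t^\nu\pr_\chi(n).
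\]
For fixed $n$ we have $\pr_\chi(n)=0$ when $\RE\chi(Y)$ is large.

\begin{fact}[{\cite{ACG}, \cite[\S\S2.1, 5.1]{SST}}]\label{fact:groebner}
Every left ideal $I$ of a Weyl algebra has a finite subset whose initial forms generate $\operatorname{in}_{(-w,w)}I$ for all weights $w$. If $I$ is holonomic and $w\ne0$, then $\operatorname{in}_{(-w,w)}I$ contains a nonzero polynomial in $\sum w_jx_j\partial_j$.
\end{fact}

\begin{lemma}\label{lem:generic}
There is a finite arrangement of rational hyperplanes in $\fa$, including the root hyperplanes and having pointed chambers, with the following property. Let $C$ be a dominant chamber. On each chart, $\C[\bl]$ acts locally finitely on all $M_\Omega/V^k$ for $Y\in C$, and $\ker\pr_\chi$ is independent of $Y\in C$.
\end{lemma}

\begin{proof}
A basis of $\Lambda$ makes $\Omega$ open in an affine space. Then $M_\Omega$ is holonomic over the Weyl algebra, so it has a generator $n_0$. Apply Fact~\ref{fact:groebner} to the annihilator of $n_0$. Take the hyperplanes $\nu(Y)=\nu'(Y)$, where $\nu\ne\nu'$ are degrees occurring in an element of the finite subset. Do this for all charts, and refine the arrangement as required.

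On $C$, each initial form is a fixed homogeneous component. Applying the second assertion of Fact~\ref{fact:groebner} to a basis of $\fa$ contained in $C$, we get an ideal $\mathfrak j\subset\C[\bl]$ of finite codimension with
\begin{equation}\label{eq:indicial}
\mathfrak j\,n_0\subset\sum_{\nu|_C<0}\cA_0t^\nu n_0 .
\end{equation}
The filtration $\sum_{\nu(Y)\le k}\cA_0t^\nu n_0$ is commensurable with $V$. Its graded module is generated by an element killed by $\mathfrak j$. This proves local finiteness.

Suppose that $\pr^Y_\chi(n_0)\ne0$ and that $\chi$ is not a zero of $\mathfrak j$. By \eqref{eq:indicial}, $\pr^Y_{\chi-\nu}(n_0)\ne0$ for some $\nu$ with $\nu|_C<0$. This step raises $\chi(Y)$ by at least one, so its repetition ends at a zero of $\mathfrak j$. Hence $\RE\chi(Y')$ is bounded above on all such $\chi$, for every $Y'\in C$. Thus each $\pr^Y_\chi$ kills $V^k_{Y'}$ for $k\ll0$, and so it factors through $\pr_\chi^{Y'}$. Now exchange $Y$ and $Y'$.
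\end{proof}

From now on $Y$ lies in a chamber, $\cE=\cE^Y$, and $\chi\in\fa^*$ is dominant. We put $a=\chi(Y)$. Note that $(w\chi)(Y)<a$ whenever $w\chi\ne\chi$.

\begin{fact}[Beilinson--Bernstein \cite{BB}]\label{fact:BB}
Consider $\D$-modules with generalized twist $\chi$ on $\mathbb B$, or on one of its factors.
\begin{enumerate}[{\rm (i)}]
\item The functor $\Gamma$ is exact. It sends simple objects to simple modules or to zero, also in equivariant categories.
\item If $\chi$ is regular, every such sheaf is generated by its sections, and its subsheaves correspond bijectively to the submodules of its sections.
\item If $\nu\in\Lambda$ is dominant and $\chi+\nu$ has the same stabilizer as $\chi$, then $\Gamma(\mathcal F(\nu))$ is the translate of $\Gamma(\mathcal F)$, and the map $\Gamma(\cO(\nu))\otimes\Gamma(\mathcal F)\to\Gamma(\mathcal F(\nu))$ is onto.
\end{enumerate}
\end{fact}

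The maps $\pr_\chi$ are not $\g\times\g$-linear. We correct them by a version of Harish-Chandra's recursion. Let $Q^+$ be the monoid generated by the positive roots. We work in the ring of formal series $\sum A_\nu t^\nu$, with $A_\nu\in\D(N^-\times N^+)\otimes\C(\bl)$ and $\nu$ in finitely many translates of $-Q^+$.

Let $z_0$ be the Casimir element. There is a unique series $\bb=\sum_{\beta\in Q^+}B_\beta t^{-\beta}$ with $B_0=1$ and $\bb z_0=\gamma(z_0)(\bl)\bb$. Indeed, the recursion divides by $2\langle\bl,\beta\rangle+|\beta|^2$. Hence the $B_\beta$ are regular at every dominant $\chi$. For $\xi\in\cU(\g\times\g)$, the series $\bb\xi\bb^{-1}$ commutes with $\langle\bl,\bl\rangle$, so it has degree zero. Therefore
\begin{equation}\label{eq:conj}
\bb\,\xi=\xi_\infty\bb .
\end{equation}
Define $b_\chi(n)=\sum_\beta B_\beta\pr_\chi(t^{-\beta}n)$. The sum is finite. By \eqref{eq:conj} the map $b_\chi$ is $\g\times\g$-linear, and it equals $\pr_\chi$ on $V^a$.

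If $\chi'\ne\chi$ and $\chi'(Y)\ge a$, then $\chi'\notin W\chi$. So we can remove such components of the symbol of $n$, one at a time, by elements of $\cZ$. This gives the following description.
\begin{equation}\label{eq:symbol}
\parbox{0.85\textwidth}{For each $n$ there is $z\in\cZ$, with $\gamma(z)=1$ to any given order at $\chi$, such that $zn\in V^a$ has symbol $b_\chi(n)$.}
\end{equation}
Thus $b_\chi$ is independent of the chart, and it defines an $H\times K$-equivariant map $b_\chi\colon M\to\Gamma(\cE_\chi)$. By Lemma~\ref{lem:generic},
\begin{equation}\label{eq:indep}
\text{the condition $q(\bl)b_\chi(n)=0$ does not depend on $Y\in C$.}
\end{equation}

For dominant $\nu$, let $\varrho=(\varrho_{ij})$ be the matrix of $F_\nu$ in an orthonormal basis, and let $(\varrho^{ij})$ be its inverse. The component of $\varrho$ of top degree $\nu$ is a regular matrix function $\varrho^\infty$ on $G_\infty$, everywhere of rank one.

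\begin{proposition}\label{prop:onto}
We have $\Gamma(\cE_\chi)=\C[\bl]\,b_\chi(M)$.
\end{proposition}

\begin{proof}
On each chart choose finitely many $n\in V^a$ such that the $\pr_\chi(n)$ generate $\cE_\chi$. If $\nu$ is a large multiple of $2\rho$, then each $t^\nu n$ extends to $G$. So $b_{\chi+\nu}(M)$ generates $\cE_{\chi+\nu}$, and the proposition holds for $\chi+\nu$ by Fact~\ref{fact:BB}(ii). We descend from $\chi+\nu$ to $\chi$ by means of three identities.

First, let $z\in\cZ$. The operator $z'=\sum_{i,j}\varrho^{ij}z\varrho_{ji}$ is bi-invariant, so it lies in $\cZ$. Apply it to irreducible characters and evaluate at the identity. This gives
\begin{equation}\label{eq:trace}
\gamma(z')(\lambda)=\sum_\mu\gamma(z)(\lambda+\mu)\frac{\varpi(\lambda+\mu)}{\varpi(\lambda)},
\end{equation}
where $\mu$ runs over the weights of $F_\nu$ with multiplicity.

Second, we claim that
\begin{equation}\label{eq:weights}
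\bb\varrho^{ij}\bb^{-1}=\sum_{\mu\text{ a weight of }F_\nu}A^{ij}_\mu t^{-\mu}.
\end{equation}
Suppose that $\eta=\sum\gamma(z_k)\otimes\gamma(\tilde z_k)$ vanishes at all $(\lambda,\lambda+\mu)$ with $\mu$ a weight. Then $\sum z_k\varrho^{ij}\tilde z_k$ kills $\C[G]$, so it is zero. By \eqref{eq:conj}, $\eta(\bl,\bl+\mu')$ kills the coefficient of $t^{-\mu'}$ in $\bb\varrho^{ij}\bb^{-1}$. If $\mu'$ is not a weight, we can choose $\eta$ so that this factor is nonzero. This proves \eqref{eq:weights}.

Third, there is $\zeta=\sum_kq_k\otimes\gamma(z_k)\in\C[\ft^*]\otimes\C[\ft^*]^W$ such that
\begin{equation}\label{eq:zeta}
\zeta(\lambda,\lambda+\mu)=0\ \text{ for weights }\mu\ne\nu,\qquad
\zeta(\lambda,\lambda+\nu)=\varpi(\lambda)p(\lambda),\quad p(\chi)\ne0 .
\end{equation}
To construct it, write $p_k(x)-p_k(y)=\sum_ld_{kl}(x,y)(x_l-y_l)$ for the basic invariants $p_k$ of $W$, and put $d=\det(d_{kl})$. Then $d(x,wx)=0$ for $w\ne1$, and $d(x,x)\doteq\varpi(x)$. Put
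\[
e(x,y)=\prod_{w\in W}\prod_{\mu\ne\nu}(y-wx-\mu)(Y),\qquad
\zeta(x,y)=\sum_{w\in W}d(x,wy-\nu)\,e(x,wy).
\]
Every factor of $e(\chi,\chi+\nu)$ is positive, and \eqref{eq:zeta} follows.

By \eqref{eq:conj}, \eqref{eq:weights} and \eqref{eq:zeta},
\begin{equation}\label{eq:lower}
\sum_kq_k(\bl)\,\bb\,\varrho^{ij}z_k=A^{ij}t^{-\nu}\bb
\end{equation}
for some $A^{ij}$ of degree zero. The coefficients on the left are regular at $\chi$, hence so is $A^{ij}$. Multiply \eqref{eq:lower} on the right by $\varrho_{ji}$, sum, and use \eqref{eq:trace}. The terms of degree zero give
\begin{equation}\label{eq:unit}
\sum_{i,j}A^{ij}t^{-\nu}\varrho^\infty_{ji}=p(\bl)\varpi(\bl+\nu).
\end{equation}

Now let $f\in\Gamma(\cE_\chi)$. By the first paragraph, $\varrho_{ji}^\infty f=\sum_lr_l(\bl)b_{\chi+\nu}(n_{jil})$ for some polynomials $r_l$ and some $n_{jil}\in M$. By \eqref{eq:unit} and \eqref{eq:lower},
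\[
p(\bl)\varpi(\bl+\nu)f=\sum_{i,j,k,l}r_l(\bl+\nu)\,q_k(\bl)\,b_\chi(\varrho^{ij}z_kn_{jil}).
\]
The same proof gives this identity on every chart. Since $p(\chi)\varpi(\chi+\nu)\ne0$, the operator on the left has a polynomial inverse on $\cE_\chi$.
\end{proof}

\section{The Hermitian form at infinity}\label{sec:form}

In this section we specialize the pairing $S$ and compare the result with the $L^2$-inner product.

The pairing $S$ is nondegenerate in the sense of \cite{Ka87}, because $\cM$ is locally a sum of delta modules of a submanifold. By \cite{Ka87} it extends to a nondegenerate pairing on the minimal extension of $\cM$ to $G_Y$. On a chart let $x=t^{-\nu_0}$, where $\nu_0(Y)=1$, be an equation of $\Sigma_Y$. Haar measure is $|t^{2\rho}|^2\,dn^-d^\times t\,dn^+$, and we use it to view $S$ as a generalized function. Consider densities
\begin{equation}\label{eq:density}
\omega_s=|t^\rho|^2|x|^{2(a+s)}\eta_s\,dn^-d^\times t\,dn^+,
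\end{equation}
where $\eta_s\in C_c^\infty(\Omega_Y)$ is entire in $s$.

\begin{fact}[{Sabbah \cite[\S\S2--3]{Sa}}]\label{fact:sabbah}
Let $n,n'\in V^a$. The integral $\int S(n,n')\omega_s$, defined for $\RE s\gg0$, continues meromorphically and has no pole in $\RE s>0$. Its polar part at $s=0$ depends only on the symbols $e,e'\in\gr^a$ and on $\eta_s|_{\Sigma_Y}$. The residue, for $\eta_s$ independent of $s$, is a nondegenerate pairing on the sheaf $\gr^a$ with values in distributions on $\Sigma_Y$.
\end{fact}

Hence there is a unique generalized function
\[
S_\infty(e,e')=|t^\rho|^{-2}|x|^{-2a}\sum_kT_k\,(\log|x|)^k
\]
on $G_\infty$, with distributions $T_k$ on $\Sigma_Y$, which has the same polar parts. The families \eqref{eq:density} are stable under changes of chart and under logarithmic vector fields. So $S_\infty$ is global, $H\times K$-equivariant, and sesquilinear over the operators preserving $\gr^a$. It also satisfies $S_\infty(t^\nu e,t^\nu e')=|t^\nu|^2S_\infty(e,e')$.

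The compact torus $T\cap U$ acts on generalized functions with weights in $\Lambda$. So $\cE_\chi$ is orthogonal to $\cE_{\chi'}$ unless $\chi'\in\chi+\Lambda$, and in that case $\cE_{\chi'}$ is a twist of $\cE_\chi$. Therefore $S_\infty$ is nondegenerate on the sheaf $\cE_\chi$.

Define $\kappa_\infty\colon U\backslash G_\infty/U\xrightarrow{\sim}\fa$ by $e^{\nu(\kappa_\infty)}=\|\varrho^\infty\|^2$. For $e,e'\in\Gamma(\cE_\chi)$, let $Q(e,e')$ be $e^\rho$ times the $U\times U$-average of $S_\infty(e,e')$, viewed as a function on $\fa$. This form is invariant under $\mathfrak u\times\mathfrak u$ and under $H\cap U$. For real polynomials $q$,
\begin{equation}\label{eq:Q}
Q(q(\bl)e,e')=q(\partial)Q(e,e')=Q(e,q(\bl)e').
\end{equation}
In particular $Q(e,e')$ is $e^\chi$ times a polynomial.

\begin{lemma}\label{lem:nondeg}
The form $Q$ is nondegenerate on $\Gamma(\cE_\chi)$.
\end{lemma}

\begin{proof}
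Suppose first that $\chi$ is regular. The radical is stable under $\g\times\g$ and $\bl$. If it is nonzero, it contains an eigenvector $e$ of $\bl$. Since $T\cap U$ acts semisimply, $S_\infty(e,e')$ is then homogeneous of degree $|t^{\chi-\rho}|^2$ for each $e'\in\Gamma(\cE_\chi)$. So it is a distribution vector in a spherical principal series of $G\times G$.

All derivatives of this vector have zero $U\times U$-average. Hence its Poisson transform, which is real analytic, vanishes. The Poisson transform is injective for dominant $\chi$ \cite{Kos}, so $S_\infty(e,e')=0$. Global sections generate $\cE_\chi$, so $e=0$. This is a contradiction.

In general, choose a regular dominant $\nu$ and consider the equivariant injection
\[
\iota\colon\cE_\chi\to\End(F_\nu)\otimes\cE_{\chi+\nu},\qquad e\mapsto\varrho^\infty e .
\]
The target is filtered by twists with parameters $(\chi+\nu-\mu,\chi+\nu-\mu')$, where $\mu,\mu'$ are weights of $F_\nu$. We have $\chi+\nu-\mu\in W\chi$ only for $\mu=\nu$. So the image of $\iota$ is a full generalized eigenspace of $\cZ\otimes\cZ$.

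The form $\tilde Q=\sum_{i,j}Q(e_{ij},e'_{ij})$ on sections of the target is nondegenerate by the regular case. It is $\mathfrak u\times\mathfrak u$-invariant and all parameters are real, so distinct generalized eigenspaces are orthogonal. Hence $\tilde Q$ is nondegenerate on the image of $\iota$. Finally $\tilde Q(\iota e,\iota e')=e^\nu Q(e,e')$.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $\chi\in\overline C$ and $u\in M^H$. There is $Y\in C$ such that, for all $v\in M^H$,
\[
Q\bigl(\varpi(\bl)b_\chi u,\ b_\chi v\bigr)\doteq m_{u,v}(\{\chi\})\,e^\chi .
\]
\end{proposition}

\begin{proof}
The measure $m_{u,v}$ is absolutely continuous with respect to $m_{u,\theta u}$. By Lemma~\ref{lem:positive}, it is a sum of densities on finitely many $L^t$, which depend only on $u$. If $L$ meets $W\chi$, then $|c_L|\le|\chi|$. For such $L$, either $c_L=\chi$ or $\langle c_L,\chi\rangle<|\chi|^2$. We can therefore choose $Y\in C$, close to the direction of $\chi$ if $\chi\ne0$, so that for all $L$ meeting $W\chi$,
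\begin{equation}\label{eq:Y}
c_L(Y)<a\ \text{ unless }c_L=\chi,\qquad Y\not\perp V_L\ \text{ unless }V_L=0 .
\end{equation}

Put $e=b_\chi u$ and $e'=b_\chi v$. Applying to $u$ and $v$ an element $z\in\cZ$ with $\gamma(z)=1$ to high order at $\chi$ changes neither side of the assertion. So by \eqref{eq:symbol} we may assume that $u,v\in V^a$ have symbols $e,e'$. We may also assume that only flats meeting $W\chi$ occur in $m_{u,v}$.

Let $\varphi\in C_c^\infty(\fa)$ and $\varphi_\tau(y)=\varphi(y-\tau Y)$. By \eqref{eq:Y} and the Riemann--Lebesgue lemma,
\[
e^{-a\tau}\int\hat\varphi_\tau\,dm_{u,v}\longrightarrow\hat\varphi(\chi)\,m_{u,v}(\{\chi\})\qquad(\tau\to\infty).
\]
Fix a large $\tau_0$ and put $F^s=\int_{\tau_0}^\infty e^{-(a+s)\tau}F_{\varphi_\tau}d\tau$. By Theorem~\ref{thm:formula}(i), $\langle S(u,v),F^s\rangle$ extends holomorphically to $\RE s>0$, and
\begin{equation}\label{eq:abel}
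\lim_{s\downarrow0}s\,\langle S(u,v),F^s\rangle\doteq\hat\varphi(\chi)\,m_{u,v}(\{\chi\}).
\end{equation}

We now compute the polar part geometrically. For dominant $\nu$, the function $e^{\nu(\kappa)}$ is the squared operator norm of $\varrho$. The matrix $t^{-\nu}\varrho$ is regular on $\Omega_Y$ and has rank one on $\Sigma_Y$. Hence $\kappa-\log|t|^2$ extends smoothly across $\Sigma_Y$, with boundary value $\kappa_\infty-\log|t|^2$. Likewise $(e^\rho/\Delta)\circ\kappa$ extends smoothly, with boundary value $1$.

For large $\tau_0$, the support of $\varphi_\tau$ is strictly dominant. So $F^sdg$ is a finite sum of densities \eqref{eq:density}. Its leading part is obtained by replacing $\kappa$ with $\kappa_\infty$ and $\Delta$ with $e^\rho$. The invariant measure of $G_\infty$ pushes forward to a multiple of $e^{2\rho}dy$. By Fact~\ref{fact:sabbah} and \eqref{eq:Q}, the polar part of $\langle S(u,v),F^s\rangle$ at $0$ is therefore, up to a constant, that of
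\[
\int_{\tau_0}^\infty e^{-s\tau}P(\tau)\,d\tau,\qquad P(\tau)=e^{-a\tau}\int_\fa Q(\varpi(\bl)e,e')\,\varphi_\tau .
\]
Here $P$ is a polynomial. By \eqref{eq:abel} the pole is at most simple. So $P$ is constant, and $P(0)\doteq\hat\varphi(\chi)m_{u,v}(\{\chi\})$. Since $\varphi$ is arbitrary, the proposition follows.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:formula}(ii), all atoms of the measures $m_{u,v}$ lie in $\fa^*$. Together with \eqref{eq:dense}, this proves the first assertion.

Let $\chi\in\overline C$ and $u\in M^H$. We claim that, for every polynomial $q$,
\begin{equation}\label{eq:key}
q(\bl)\varpi(\bl)b_\chi u=0\iff q(\chi)P_\chi u=0 .
\end{equation}
By \eqref{eq:indep} we may take $Y$ as in Proposition~\ref{prop:compare}. Put $e=q(\bl)\varpi(\bl)b_\chi u$. Then
\[
Q(e,b_\chi v)\doteq q(\chi)\,(P_\chi u,\theta v)\,e^\chi\qquad(v\in M^H).
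\]
Taking $v=\theta u$ proves $\Rightarrow$. Conversely, let $q(\chi)P_\chi u=0$. Since $H$ is reductive, Proposition~\ref{prop:onto} gives $\Gamma(\cE_\chi)^H=\C[\bl]b_\chi(M^H)$. By \eqref{eq:Q}, $e$ is orthogonal to this space. It is also orthogonal to the other $H$-isotypic components, because $Q$ is $(H\cap U)$-invariant. So $e=0$ by Lemma~\ref{lem:nondeg}, and \eqref{eq:key} is proved.

By \eqref{eq:key}, $\bl$ acts by the scalar $\chi$ on $\varpi(\bl)b_\chi(M^H)$, and this module is isomorphic to $P_\chi M^H$. Using the exactness of $\Gamma$, we obtain
\[
\Gamma(\varpi(\bl)\cE_\chi)^H=\varpi(\bl)\C[\bl]b_\chi(M^H)=\varpi(\bl)b_\chi(M^H)\simeq P_\chi M^H .
\]
The space $P_\chi L^2(X_0)$ is a finite sum $\bigoplus\pi\widehat\otimes\mathcal H_\pi$. By \eqref{eq:dense}, its submodule $P_\chi M^H$ is $\bigoplus\pi_K\otimes\mathcal H_\pi^0$ with $\mathcal H^0_\pi$ dense in $\mathcal H_\pi$. So the multiplicities agree.
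\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
Only finitely many cosets $\chi+\Lambda$ contribute. Triangulate the dominant faces of the arrangement. Then the dominant points of these cosets form a finite disjoint union of sets $\chi_0+\N\mu_1+\dots+\N\mu_l$. Each such set lies in one face, and the $\mu_j\in\Lambda$ are linearly independent elements of its closure. It suffices to treat one set. Choose a chamber whose closure contains it.

Let $\mu=\sum k_j\mu_j$. The factors of $\varpi(\bl)$ which are not invertible on $\cE_{\chi_0}$ commute with $t^\mu$. Hence $\varpi(\bl)\cE_{\chi_0+\mu}$ is the twist of $\varpi(\bl)\cE_{\chi_0}$ by $\mu$. Since $K$ has finitely many orbits on the flag variety, the equivariant composition factors of $\varpi(\bl)\cE_{\chi_0}$ are external products $\mathcal J\boxtimes\mathcal I$. Here $\mathcal J$ is simple and $H$-equivariant, and $\mathcal I$ is simple and $K$-equivariant. By Fact~\ref{fact:BB} and the semisimplicity in Theorem~\ref{thm:main},
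\[
\Gamma(\varpi(\bl)\cE_{\chi_0+\mu})^H\simeq\bigoplus_{\mathcal J\boxtimes\mathcal I}\Gamma(\mathcal J(\mu))^H\otimes\Gamma(\mathcal I)[\mu].
\]
We may discard the terms with $\Gamma(\mathcal I)=0$. In the others, $\Gamma(\mathcal I)[\mu]$ is irreducible.

Put $E=\bigoplus_j\Gamma(\cO(\mu_j))$. By Fact~\ref{fact:BB}(iii), $\bigoplus_\mu\Gamma(\mathcal J(\mu))$ is finitely generated over $\cU(\g)\ltimes\operatorname{Sym}E$. Filter it $H$-equivariantly by the order in $\cU(\g)$. The graded module is finitely generated over $\operatorname{Sym}(\g\oplus E)$. By Hilbert's theorem, its $H$-invariants form a finitely generated multigraded module over a polynomial ring with homogeneous variables.

Passing to an initial submodule, we get a homogeneous basis which is a finite disjoint union of sets $\{x_1^{k_1}\cdots x_d^{k_d}f:k\in\N^d\}$. The $\mu$-degree of $f$ gives one of the $\pi_j$, and the $\mu$-degrees of $x_1,\dots,x_d$ give the weights $\nu_{j1},\dots,\nu_{jd}$.
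\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
Evaluation at the base point gives the inequality $\le$, by real analyticity.

For the converse, let $\chi$ be the infinitesimal character of $\pi$, which is regular. Write $\cM^1,M^1,\cE^1,b^1_\chi$ for the objects attached to the trivial subgroup. Take $Y$ in a chamber, for both arrangements, whose closure contains $\chi$. The proof of Theorem~\ref{thm:main} for $L^2(G_\R)$ shows that $b_\chi^1$ is a surjection of bimodules
\begin{equation}\label{eq:group}
M^1\to\Gamma(\cE^1_\chi)\simeq\bigoplus_{\pi'}\pi_K'^\vee\otimes\pi'_K,
\end{equation}
where $\pi'$ runs over the discrete series of $G_\R$ with infinitesimal character $\chi$.

For a $K_H$-equivariant $\D$-module $\mathcal F$ on an $H$-variety with action map $\alpha$, put
\[
\Av\mathcal F=\bigl(\alpha_*(\cO_H\boxtimes\mathcal F)\bigr)_{\fh,K_H},
\]
with coinvariants taken along the fibers of $\alpha$. Then $\cM=\Av\cM^1$ and $M^H=(M^1)_{\fh,K_H}$. The functor $\Av$ is right exact. It also applies to modules over logarithmic operators on $G_Y$, since $H$ preserves $\Sigma_Y$.

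On a chart, $\Av(\cM^1/V^{<a})$ is thus a quotient of $M_\Omega$. Since the actions of $H$ and $T$ on $G_\infty$ commute, $\bl$ acts locally finitely on this quotient, with $\chi$-component $\Av\cE^1_\chi$. A generator of $M_\Omega$ comes from some $\Av(V^{k}\cM^1)$. So the quotient map kills $V^{k'}M_\Omega$ for $k'\ll0$. Therefore the map $M_\Omega\to\Av\cE_\chi^1$ factors through $\pr_\chi$.

Let $u\in M^H$ be the class of $n\in M^1$, and suppose that $P_\chi u=0$. Then $b_\chi u=0$ by \eqref{eq:key}. Choose $z$ as in \eqref{eq:symbol} for both $u$ and $n$. Then $\pr_\chi(zu)=0$, so $1\otimes b^1_\chi n$ vanishes in $\Av\cE_\chi^1$ on every chart. By Fact~\ref{fact:BB}(i),
\[
\Gamma(\Av\cE^1_\chi)^H=\Gamma(\cE^1_\chi)_{\fh,K_H}.
\]
Hence the surjection $M^H\to(\pi_K^\vee)_{\fh,K_H}\otimes\pi_K$ induced by \eqref{eq:group} factors through $P_\chi M^H$. So the multiplicity of $\pi$ is at least $\dim(\pi_K^\vee)_{\fh,K_H}$. By complex conjugation this equals $\dim(\pi_K)_{\fh,K_H}$.
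\end{proof}

\section{Examples}

Two known cases illustrate the factor $\varpi(\bl)$.

\subsection{$\mathrm{SL}(2,\R)$}
Let $H_0$ be trivial and identify $\Lambda$ with $\mathbb Z$, so that $\rho=1$. The closure of $K\simeq\C^\times$ meets $\Sigma_Y=\mathbb P^1\times\mathbb P^1$ transversally at two points. So $\cE_\chi$ vanishes for $\chi\notin\mathbb Z$. For $\chi\in\mathbb Z$ it is a sum of two point modules, on which $\bl$ is scalar.

For $\chi\ge1$ the sections give the holomorphic and antiholomorphic discrete series. For $\chi=0$ they give the two limits of discrete series. These are killed by $\varpi(\bl)$, in agreement with their absence from the discrete spectrum.

\subsection{$\mathrm{SO}_0(3,1)\backslash\mathrm{SO}_0(4,1)$}
Here $G=\mathrm{SO}(5,\C)$ and $HK$ is the hypersurface $g_{15}=0$. Let $\alpha=\epsilon_1-\epsilon_2$. Near infinity the equation becomes
\[
x_1x_2+t^{-\alpha}f=0,
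\]
where $x_1=0$ and $x_2=0$ are the $H$-stable and $K$-stable divisors in the two flag varieties. The function $f$ is a unit at a general point of $x_1=x_2=0$. This is a degeneration to a node. So $\langle\bl,\alpha^\vee\rangle$ has a Jordan block of size two. Near such a point, the image of its nilpotent part is $\delta_{x_1=0}\boxtimes\delta_{x_2=0}$.

Take $\chi=(\frac12,\frac12)$, which is singular for $\alpha$. Constituents with smaller support are supported on a closed orbit in one factor, and they have no sections at $\chi$. The sections of each $\delta_{x_j=0}$ contain every spherical harmonic of $\mathrm{SO}(4)$ once. Taking $H$-invariants leaves one copy of the spherical complementary series with infinitesimal character $\chi$.

This is the exceptional discrete series of de Sitter space. It occurs twice in $C^\infty(X_0)$ but once in $L^2(X_0)$; compare \cite{KKS}. So Theorem~\ref{thm:frob} does not extend to all discrete series of $X_0$, whereas Theorem~\ref{thm:main} gives the correct multiplicity.

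\end{document}
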